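\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hpi}{\widehat{\pi}}
\newcommand{\Msm}{M^{\mathrm{sm}}}
\DeclareMathOperator{\gr}{gr}
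\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}

\title{Fourier--Mukai transforms of differential forms on Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maulik, Shen and Yin conjectured that the Fourier--Mukai transform of the sheaf of $k$-forms on an integrable system agrees, in the formal neighborhood of the zero section, with the associated graded of the $k$-th Hodge module in the decomposition theorem. We prove this conjecture, and extend it to torsion sections and to projective Lagrangian fibrations with arbitrary fibers. The main step is a degeneration theorem for vertical vector fields which holds for every projective morphism of smooth varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi\colon M\to B$ be an \emph{integrable system}, that is, a projective Lagrangian fibration of a smooth symplectic variety of dimension $2n$ over a smooth base, with integral fibers and a section. Put $J=\Pic^0(M/B)$. The normalized Poincar\'e bundle $\cL$ on $M\times_BJ$ defines a Fourier--Mukai functor
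\begin{equation}\label{fm}
\phi(\cF)=\rR\,\mathrm{pr}_{J*}(\mathrm{pr}_M^*\cF\otimes\cL^\vee)\otimes\omega_B^{-1}[n],
\end{equation}
and Arinkin and Fedorov \cite{AF} proved that $\phi(\cO_M)$ is the structure sheaf of the zero section. On the topological side one has the decomposition theorem
\[
\rR\pi_*\mathbb{Q}_M[n]\simeq\bigoplus_{k=0}^{2n}P_k[-k].
\]
By Saito's theory \cite{Sa} each $P_k$ is a Hodge module. In particular, it gives a filtered left $\cD_B$-module, and hence a coherent sheaf $\gr(P_k)$ on $T^*B$. The sheaf $\gr(P_0)$ is again the structure sheaf of the zero section.

Maulik, Shen and Yin proposed that this coincidence persists in all degrees. A relatively ample line bundle identifies the formal neighborhood of the zero section of $J$ with the formal neighborhood $\hB$ of the zero section of $T^*B$. Their \emph{Fourier--Mukai/Decomposition correspondence} \cite[Conj.~0.1]{MSY} predicts that
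\begin{equation}\label{conj}
\phi(\Omega_M^k)|_{\hB}\simeq\gr(P_k)|_{\hB}\qquad(0\le k\le 2n).
\end{equation}
This is a sheaf-theoretic refinement of the ``perverse $=$ Hodge'' identity of \cite{SY}. In \cite{MSY} both sides are shown to be Cohen--Macaulay of dimension $n$, and (\ref{conj}) is verified for $k=0,2n$, for smooth $\pi$, and for elliptic surfaces with nodal fibers over a non-proper curve; the case of cuspidal fibers is sketched.

The strongest general result so far is due to Schnell \cite{Sch}. He proved a linearized form of (\ref{conj}) for all K\"ahler Lagrangian fibrations: the BGG correspondence takes $\gr(P_k)$ to the \emph{associated graded} of $\rR\pi_*\Omega^k_M$ for the perverse filtration, viewed as a module over the exterior algebra of $\rR^1\pi_*\cO_M$. The left-hand side of (\ref{conj}), however, depends on the action of $\rR\pi_*\cO_M$ on $\rR\pi_*\Omega^k_M$ itself, and the associated graded a priori forgets part of this action. To our knowledge, the conjecture as stated has remained open.

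We prove (\ref{conj}) for every integrable system (Theorem \ref{main}). We also describe $\phi(\Omega^k_M)$ near every torsion point of $J$ (Corollary \ref{tors}). Both statements follow from Theorem \ref{lagr}, which requires neither a section nor integral fibers. It applies, for instance, to the whole Hitchin fibration in coprime rank and degree.

Here is the idea. Locally on $B$ the map $\pi$ is given by functions $f_1,\ldots,f_n$. Let $v_i$ be their Hamiltonian vector fields, $\tau_i$ the fiber coordinates on $T^*B$, and $w$ a $(1,1)$-form representing the polarization. Consider three operators on forms:
\[
\beta=\sum\tau_i\,df_i\wedge,\qquad \iota=\sum\tau_i\,\iota_{v_i},\qquad \theta=\iota(w)\wedge.
\]
The twisted differential $\db+\beta$ computes the sheaves $\gr(P_k)$, while $\db+\theta$ computes the sheaves $\phi(\Omega^k_M)|_{\hB}$. The symplectic form turns $\db+\beta$ into $\db+\iota$, and
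\[
e^{-w}(\db+\iota)\,e^{w}=\db+\theta+\iota.
\]
It remains to remove the last term. We show that the spectral sequence leading from the cohomology of $\db+\theta$ to that of $\db+\theta+\iota$ degenerates (Theorem \ref{deg}). The reason is that $e^{-w}$ moves a reindexed perverse filtration into a position opposite to the filtration by the degree of forms.

Two comments on the origin of the method are in order. The three operators, and the idea of relating them through the symplectic form and the relative hard Lefschetz theorem, come from \cite{Sch}; the use of $\db+\theta$ to describe deformations of a line bundle goes back to Green and Lazarsfeld \cite{GL}. What we add is Theorem \ref{deg}, which allows one to compare the complexes themselves, and the passage from there to the normalized Poincar\'e bundle.

Also, Theorem \ref{deg} involves no symplectic form. It is a relative version of the degeneration theorem of Carrell and Lieberman \cite{CL}, which for projective varieties is the case where $B$ is a point and $\theta$ is exact. Like theirs, our proof uses Deligne's Lefschetz argument \cite{De}.

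\medskip
\noindent{\bf Conventions.} A \emph{variety} is a separated integral scheme of finite type over $\CC$. Complexes are cohomological, and tensor products obey the Koszul sign rule. We often omit pullbacks from the notation.

\section{An algebraic Dolbeault complex}

In this section and the next, $\pi\colon M\to B$ is an arbitrary projective morphism of smooth varieties, $d=\dim M$ and $n=\dim B$. We fix a vector bundle $\cV$ on $M$ with a flat connection which becomes trivial on a finite \'etale cover. Only $\cV=\cO_M$ is needed for (\ref{conj}). We also fix a \emph{Lefschetz class} $\eta\in\rH^1(M,\Omega^1_M)$, by which we mean a non-zero complex multiple of the first Chern class of a $\pi$-ample line bundle.

\subsection{}\label{dolb} Since (\ref{conj}) is an algebraic statement, we use an algebraic substitute for smooth forms. By the lemma of Jouanolou and Thomason \cite[Prop.~4.4]{We}, there is a torsor $\rho\colon\widetilde M\to M$ under a vector bundle such that $\widetilde M$ is affine. Let
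\[
\cA^*=\rho_*\Omega^*_{\widetilde M/M}
\]
be the relative de Rham complex. This is a bounded sheaf of graded commutative dg $\cO_M$-algebras. Locally it is the tensor product of $\cO_M$ with the de Rham algebra of an affine space, so $\cF\to\cF\otimes\cA^*$ is a resolution for every quasi-coherent $\cF$. The terms of this resolution have no higher cohomology on any open set whose preimage in $\widetilde M$ is affine. This includes $M$, its affine open subsets, and $\pi^{-1}(U)$ for $U\subset B$ affine.

Set $\cA^{p,q}=\Omega^p_M\otimes\cA^q$. These sheaves form a graded commutative algebra, and the differential of $\cA^*$ extends to an odd derivation $\db$ of bidegree $(0,1)$ which kills $\Omega^*_M$. Put
\[
C^{p,q}=\pi_*(\cA^{p,q}\otimes\cV),\qquad C=\bigoplus_{p,q}C^{p,q}.
\]
Then $(C^{p,*},\db)$ is a bounded complex of quasi-coherent $\cO_B$-modules representing $\rR\pi_*(\Omega^p_M\otimes\cV)$. We choose a cocycle $w\in\Gamma(M,\cA^{1,1})$ representing $\eta$. It is even and nilpotent.

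\subsection{} Let $S=\Sym T_B$, so that $T^*B=\Spec_B S$, and let $\beta\in\Gamma(M,\Omega^1_M\otimes\pi^*T_B)$ be the differential of $\pi$. If $t_1,\ldots,t_n$ are \'etale coordinates on $B$, then
\[
\beta=\sum_i\tau_i\,df_i,\qquad f_i=\pi^*t_i,\quad \tau_i=\partial/\partial t_i\in S.
\]
Consider the complex of $S$-modules
\[
K=(C\otimes S,\ \db+\beta),\qquad K^j=\bigoplus_{p+q=d+j}C^{p,q}\otimes S.
\]
Let $\cP_j=\cH^j\pi_+(\omega_M\otimes\cV)$ be the $j$-th direct image, a right $\cD_B$-module with its Hodge filtration $F$. The following statement contains all the Hodge theory that we use.

\begin{proposition}[Laumon, Saito]\label{saito}$\,$
\begin{enumerate}
\item[i)] One has $\cH^j(K)\simeq\gr^F\cP_j$. This is a coherent graded $S$-module whose support in $T^*B$ has dimension at most $n$.
\item[ii)] The map $w^j\colon\cH^{-j}(K)\to\cH^j(K)$ is an isomorphism for every $j\ge0$.
\end{enumerate}
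\end{proposition}

\noindent{\bf Proof.} The filtered direct image is $\rR\pi_*$ of the de Rham complex $\Omega^{d+*}_M\otimes\cV\otimes\pi^*\cD_B$. The associated graded of the latter is $(\Omega^{d+*}_M\otimes\cV\otimes\pi^*S,\beta)$, whose direct image is represented by $K$; see \cite{La} and \cite[Sect.~2.3]{Sa}.

Suppose that $\cV=\cO_M$. By \cite[Thm.~5.3.1]{Sa}, the filtered direct image is strict, the modules $\cP_j$ are holonomic with good filtrations, and the $j$-th power of a relatively ample class is a filtered isomorphism $\cP_{-j}\to\cP_j(j)$. On the associated graded complex this class acts by cup product with its image in $\rH^1(M,\Omega^1_M)$. Both claims follow.

In general, the flat bundle $\cV$ is a direct summand of a sum of copies of $g_*\cO_{M'}$ for a finite \'etale $g\colon M'\to M$. Apply the previous case to $\pi g$ and pass to a direct summand. \hfill$\blacksquare$

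\section{Degeneration for vertical vector fields}

\subsection{}\label{vert} Let $\cE$ be a vector bundle on $B$, and let $v\in\Gamma(M,T_M\otimes\pi^*\cE)$ satisfy $d\pi(v)=0$. Call an open set $U\subset B$ \emph{small} if it is affine, carries \'etale coordinates, and $\cE|_U$ is trivial. In a basis $s=(s_a)$ of $\cE|_U$ we have
\[
v=\sum_a s_av_a,\qquad v_a(f_i)=0.
\]
Contraction with the vector field $v_a$ extends to an odd $\cA^*$-linear derivation $\iota_a$ of bidegree $(-1,0)$. The operators $\iota_a$ anticommute with one another, with $\db$, and with multiplication by the $df_i$. The expressions
\[
\iota=\sum_as_a\iota_a,\qquad\theta=\iota(w)\in\Gamma(M,\cA^{0,1}\otimes\pi^*\cE)
\]
do not depend on the basis, and $\db\theta=\iota\theta=0$.

Put $\hC=\prod_{r\ge0}C\otimes\Sym^r\cE$, so that $\hC(U)=C(U)[\![s]\!]$ for small $U$. Placing $\hC^{p,q}$ in degree $q-p$, we get two complexes of modules over $\prod_r\Sym^r\cE$:
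\[
Z=(\hC,\ \db+\iota),\qquad L=(\hC,\ \db+\theta+\iota).
\]
By the Leibniz rule, $(\db+\iota)(e^wx)=e^w(\db+\theta+\iota)x$. Thus we have an isomorphism of complexes
\begin{equation}\label{twist}
e^{-w}\colon Z\stackrel{\sim}{\longrightarrow}L.
\end{equation}
The complex $L$ is filtered by the subcomplexes $L_{<m}=\bigoplus_{p<m}\hC^{p,*}$. The quotient $L_{<p+1}/L_{<p}$ is, up to a shift by $p$, the complex
\[
L_p=(\hC^{p,*},\ \db+\theta),
\]
which we grade by $q$.

\begin{theorem}\label{deg}
Let $U\subset B$ be small. Then $\rH^*(L_{<m}(U))\to\rH^*(L(U))$ is injective for every $m$. Consequently, the $\cO(U)[\![s]\!]$-module $\rH^j(Z(U))$ has a finite filtration with successive quotients
\[
\rH^{j+p}(L_p(U)),\qquad 0\le p\le d.
\]
The filtration and the identification of its quotients are compatible with restriction to small open subsets.
\end{theorem}

\subsection{} We first recall a standard property of representations of $SL_2$.

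\begin{proposition}\label{sl2}
Let $G=\bigoplus_jG_j$ be a graded complex vector space, possibly of infinite dimension, with finitely many non-zero $G_j$. Let $w$ be an operator of degree $2$ such that $w^j\colon G_{-j}\to G_j$ is bijective for all $j\ge0$. Then for every $c\in\ZZ$ the composition
\[
G_{\le-c}\xrightarrow{\,e^{-w}\,}G\longrightarrow G/G_{<c}
\]
is bijective.
\end{proposition}

\noindent{\bf Proof.} The Lefschetz decomposition makes $G$ a direct sum of finite-dimensional representations of $SL_2$, with weight spaces $G_j$ and raising operator $w$. Let $\Lambda$ be the lowering operator. The Weyl element $W=e^{\Lambda}e^{-w}e^{\Lambda}$ maps $G_j$ onto $G_{-j}$, and $e^{-\Lambda}$ maps each $G_{\le j}$ onto itself. Therefore
\[
e^{-w}G_{\le-c}=e^{-\Lambda}We^{-\Lambda}G_{\le-c}=e^{-\Lambda}G_{\ge c},
\]
which is a complement to $e^{-\Lambda}G_{<c}=G_{<c}$. \hfill$\blacksquare$

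\subsection{} {\bf Proof of Theorem \ref{deg}.} The last two assertions follow from the first one, from (\ref{twist}), and from the long exact sequences of the pairs $L_{<p}\subset L_{<p+1}$, all of which are defined globally on $B$. For the first assertion it suffices to show that
\begin{equation}\label{surj}
\rH^*(L(U))\to\rH^*(L(U)/L_{<m}(U))\quad\text{is surjective.}
\end{equation}
We will construct a morphism of complexes into $L(U)$ whose composition with the projection to $L(U)/L_{<m}(U)$ is a quasi-isomorphism.

Until the end of the proof, $C$, $K$, $Z$, $L$ denote the spaces of sections over $U$. Thus $K=C[\tau_1,\ldots,\tau_n]$, and the variables $\tau_i$ are independent of the $s_a$.

\subsubsection{} We begin by replacing $(C,\db)$ with a complex on which the perverse filtration is visible. Adjoin odd variables $\xi_1,\ldots,\xi_n$ and set
\[
N=\textstyle\bigwedge(\xi_1,\ldots,\xi_n)\otimes K,\qquad d_N=\db+\beta+\sum_i\tau_i\,\partial/\partial\xi_i.
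\]
To the summand $\xi_I\tau^\alpha C^{p,q}$ we assign the \emph{weight} $p-|I|-|\alpha|$ and the \emph{degree} $q-p+|I|+2|\alpha|$. The differential $d_N$ preserves the weight and raises the degree by one. Let $N_p$ be the part of weight $p$.

Setting the $\xi_i$ and $\tau_i$ equal to zero gives a morphism
\[
\epsilon\colon(N,d_N)\to(C,\db),\qquad\epsilon(N_p)=C^{p,*}.
\]
It is a quasi-isomorphism. Indeed, on the graded pieces of the finite filtration by $p+q$ it is the Koszul resolution of each $C^{p,q}$. The operators $\iota_a$ and $w$ act on $N$, with degrees $1$ and $0$. They commute with $\epsilon$ and supercommute with $d_N$.

Consider the canonical truncations of $K$,
\[
Q_jK=\bigoplus_{i<j}K^i\ \oplus\ \ker(K^j\to K^{j+1}).
\]
They are subcomplexes of $\CC[\tau]$-modules, homogeneous for the weight and the degree. Hence the spaces $Q_jN=\bigwedge(\xi)\otimes Q_jK$ form a finite filtration of $N$ by homogeneous subcomplexes. The operators $\iota_a\colon K^j\to K^{j-1}$ and $w\colon K^j\to K^{j+2}$ send cocycles to cocycles, so
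\begin{equation}\label{shift}
\iota_a(Q_jN_p)\subset Q_{j-1}N_{p-1},\qquad w(Q_jN_p)\subset Q_{j+2}N_{p+1}.
\end{equation}

\subsubsection{} We claim that the spectral sequence of $(N,Q)$ degenerates. The natural map from $\gr^Q_jK$ to $\rH^j(K)$ is a $\CC[\tau]$-linear quasi-isomorphism commuting with $w$. By Proposition \ref{saito} ii), $w^j\colon\gr^Q_{-j}K\to\gr^Q_jK$ is therefore a quasi-isomorphism. Filtering by the number of $\xi$'s, we deduce that
\begin{equation}\label{hl}
w^j\colon\rH^*(\gr^Q_{-j}N_p)\stackrel{\sim}{\longrightarrow}\rH^*(\gr^Q_jN_{p+j})\qquad(j\ge0).
\end{equation}

Now we argue as in \cite{De}. The first page of the spectral sequence is $\bigoplus_j\rH^*(\gr^Q_jN)$. The differential $d_r$, $r\ge1$, lowers $j$ by $r$ and commutes with $w$. Assume that the earlier differentials vanish, and let $x\in\rH^*(\gr^Q_{-j}N)$, $j\ge0$, be primitive, so that $w^{j+1}x=0$. Then $w^{j+r}d_rx=0$, and (\ref{hl}) gives $d_rx=0$. The primitive elements generate the page over $\CC[w]$, so $d_r=0$.

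Put $H_p=\rH^*(N_p)=\rH^*(C^{p,*},\db)$ and $H=\bigoplus_pH_p$. By the degeneration, $\rH^*(Q_jN_p)$ embeds in $H_p$. Denote its image by $Q_jH_p$. Then
\[
G_{j,p}:=Q_jH_p/Q_{j-1}H_p=\rH^*(\gr^Q_jN_p).
\]

\subsubsection{} Fix $m$ and define a subcomplex of $N$ by
\[
Y=\bigoplus_{p\in\ZZ}Q_{p-m}N_p.
\]
We claim that the composition
\[
\psi\colon(Y,d_N)\xrightarrow{\ \epsilon\ }(C,\db)\xrightarrow{\,e^{-w}\,}(C,\db)\longrightarrow\Bigl(C\big/\bigoplus_{p<m}C^{p,*},\ \db\Bigr)
\]
is a quasi-isomorphism. On cohomology it is the map
\begin{equation}\label{opp}
\bigoplus_pQ_{p-m}H_p\xrightarrow{\,e^{-w}\,}H\longrightarrow H\big/\bigoplus_{p<m}H_p.
\end{equation}
Filter $H$ by the subspaces $\bigoplus_pQ_{2p+\nu}H_p$, $\nu\in\ZZ$, and give the source and the target of (\ref{opp}) the induced filtrations. These filtrations are finite, and $w$ preserves the one on $H$ by (\ref{shift}). The $\nu$-th graded piece of $H$ is
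\[
G=\bigoplus_pG_{2p+\nu,\,p}.
\]
Grade it by $j=2p+\nu$. By (\ref{hl}), it satisfies the hypothesis of Proposition \ref{sl2}. With $c=2m+\nu$ we have
\[
j\le p-m\iff j\le-c,\qquad\qquad p<m\iff j<c.
\]
So the $\nu$-th graded piece of (\ref{opp}) is the bijection of Proposition \ref{sl2}. This proves the claim.

\subsubsection{} By (\ref{shift}), $Y$ is stable under every $\iota_a$. We may therefore form the complex $(Y[\![s]\!],\,d_N+\iota)$, where power series are taken degree by degree. The map $\psi$ extends to a morphism of complexes
\begin{equation}\label{lift}
(Y[\![s]\!],\ d_N+\iota)\xrightarrow{\ \epsilon\ }Z\xrightarrow{\,e^{-w}\,}L\longrightarrow L/L_{<m}.
\end{equation}
Its cone has the form $(X[\![s]\!],\,\delta_0+\delta_1)$, where $(X,\delta_0)$ is the cone of $\psi$ and $\delta_1$ is homogeneous of degree one in $s$. The lowest-order term of a cocycle in this cone is $\delta_0$-closed, hence $\delta_0$-exact by the previous step. Subtracting a coboundary thus raises the order of the cocycle, and repeating this gives an $s$-adically convergent primitive. So the cone is acyclic.

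Hence (\ref{lift}) is a quasi-isomorphism. It factors through $L$, which proves (\ref{surj}). \hfill$\blacksquare$

\section{Fourier--Mukai transforms in the Lagrangian setting}

From now on, $M$ has dimension $2n$ and carries a symplectic form $\sigma$, and $\pi$ is a flat projective morphism whose smooth fibers are Lagrangian. (Flatness is automatic for Lagrangian fibrations over a smooth base \cite{Ma}.) We pass to left $\cD$-modules and to the indexing of the Introduction by setting\footnote{Changing sides also reverses the sign of the fiber coordinates on $T^*B$. This does not affect the isomorphism class of a graded $S$-module.}
\[
P_k(\cV)=\cP_{k-n}\otimes\omega_B^{-1},\qquad P_k(\cO_M)=P_k.
\]

\subsection{} For a $1$-form $\alpha$, let $\alpha^\sharp$ be the vector field with $\iota_{\alpha^\sharp}\sigma=\alpha$. We apply Section \ref{vert} to
\[
\cE=T_B,\qquad v=\beta^\sharp=\sum_i\tau_iv_i,\qquad v_i=(df_i)^\sharp,
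\]
so the variables $s_a$ are now called $\tau_i$. The fields $v_i$ are tangent to the smooth fibers, because these are Lagrangian. Hence $d\pi(v)$ vanishes on a dense open set, and so everywhere.

Let $\hB$ be the formal completion of $T^*B$ along the zero section, and let $\hpi\colon\hM=M\times_B\hB\to\hB$ be the projection. Sections of $\pi^*T_B$ are topologically nilpotent functions on $\hM$. A class $\gamma\in\rH^1(M,\pi^*T_B)$ therefore defines a line bundle $\exp(\gamma)$ on $\hM$, whose transition functions are the exponentials of a \v{C}ech cocycle for $\gamma$. In particular, this applies to the contraction $\iota_v\eta$ of a Lefschetz class with $v$. Since $-\eta$ is a Lefschetz class too, the sign conventions in this definition are immaterial.

\begin{theorem}\label{lagr}
For every Lefschetz class $\eta$ and every $0\le k\le2n$,
\[
\rR^q\hpi_*\bigl(\Omega^k_M\otimes\cV\otimes\exp(\iota_v\eta)\bigr)\otimes\omega_B^{-1}\simeq
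\begin{cases}
\gr(P_k(\cV))|_{\hB}&\text{if }q=n,\\
0&\text{if }q\ne n.
\end{cases}
\]
\end{theorem}

\noindent{\bf Proof.} Both sides are coherent sheaves on $\hB$. It suffices to identify their sections over small open sets $U$, compatibly with restriction. The ring $R=\cO_{\hB}(U)=\cO(U)[\![\tau]\!]$ is regular, Noetherian and flat over $S(U)$.

\subsubsection{}\label{s1} We first show that $L_k$ computes the direct image in the theorem. On an affine open $V\subset M$ we can write $\theta=\db h_V$ with $h_V\in\Gamma(V,\cA^0\otimes\pi^*T_B)$, and then
\[
\db+\theta=e^{-h_V}\,\db\,e^{h_V}.
\]
Hence, for each $r$, the complex $(\cA^*\otimes\pi^*(S/S_{>r}),\,\db+\theta)$ resolves a line bundle on $M_r=M\times_B\Spec_B(S/S_{>r})$, with local generators $e^{-h_V}$. The differences $h_V-h_{V'}$ form a \v{C}ech cocycle for $[\theta]=\iota_v\eta$, so this line bundle is $\exp(\iota_v\eta)|_{M_r}$. By Section \ref{dolb}, the complex $L_k(U)/(\tau)^{r+1}$ computes the cohomology of $\Omega^k_M\otimes\cV\otimes\exp(\iota_v\eta)$ on $M_r|_U$.

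By the existence theorem \cite[Sect.~5.1]{EGA}, this formal vector bundle is the completion over $U$ of a vector bundle $\cF$ on $M\times_B\Spec R$. By the theorem on formal functions \cite[Sect.~4.1]{EGA}, the cohomology groups on the $M_r|_U$ satisfy the Mittag-Leffler condition, and their limit is the cohomology of $\cF$. Therefore
\[
\Gamma\bigl(U,\,\rR^q\hpi_*(\Omega^k_M\otimes\cV\otimes\exp(\iota_v\eta))\bigr)=\rH^q(M\times_B\Spec R,\,\cF)=\rH^q(L_k(U)).
\]
As $\pi$ is flat and projective of relative dimension $n$, these are also the cohomology modules of a complex
\begin{equation}\label{perf}
E^0\to E^1\to\cdots\to E^n
\end{equation}
of finitely generated projective $R$-modules.

\subsubsection{} Next we compute the cohomology of $Z$. Define an isomorphism $\star\colon\Omega^p_M\to\Omega^{2n-p}_M$ by
\[
\star(\alpha_1\wedge\cdots\wedge\alpha_p)=\iota_{\alpha_1^\sharp}\cdots\iota_{\alpha_p^\sharp}(\sigma^n),
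\]
and extend it to $C$ by the identity on $\cA^*\otimes\cV$. It preserves the parity of $p$, so it commutes with $\db$. It also satisfies $\star\circ\beta=\iota\circ\star$. Since $p+q-2n=q-(2n-p)$, we obtain an isomorphism of complexes of $S$-modules
\[
\star\colon K\stackrel{\sim}{\longrightarrow}(C\otimes S,\ \db+\iota),
\]
where the target is graded in the same way as $Z$. The target is the direct sum over $l$ of the subcomplexes $\bigoplus_{p+r=l}C^{p,*}\otimes S_r$, and $Z$ is their product. The product of the homogeneous components of a finitely generated graded $S(U)$-module is its completion. So Proposition \ref{saito} i) gives
\begin{equation}\label{hz}
\rH^j(Z(U))\simeq\Gamma(U,\gr^F\cP_j)\otimes_{S(U)}R.
\end{equation}

\subsubsection{} By Theorem \ref{deg}, $\rH^q(L_k(U))$ is a subquotient of $\rH^{q-k}(Z(U))$. By (\ref{hz}), Proposition \ref{saito} i) and the flatness of $R$ over $S(U)$, every prime in its support has height at least $n$.

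Suppose that (\ref{perf}) is not acyclic. Let $q$ be the least index with $\rH^q(E^*)\ne0$, and let $\mathfrak p$ be an associated prime of this module. The cokernel of $E^{q-1}\to E^q$ has projective dimension at most $q$. It contains $\rH^q(E^*)$, so it has depth zero at $\mathfrak p$. The Auslander--Buchsbaum formula yields $q\ge\operatorname{ht}\mathfrak p\ge n$. Thus $\rH^q(L_k(U))=0$ for all $k$ and all $q\ne n$.

The filtration of Theorem \ref{deg} now has at most one non-zero quotient, and we get isomorphisms
\[
\rH^n(L_p(U))\simeq\rH^{n-p}(Z(U))
\]
compatible with restriction. Take $p=2n-k$. Since $\star$ identifies $L_k$ with $L_{2n-k}$, formula (\ref{hz}) gives
\[
\rH^n(L_k(U))\simeq\Gamma(U,\gr^F\cP_{k-n})\otimes_{S(U)}R.
\]
In view of Section \ref{s1}, this proves the theorem. \hfill$\blacksquare$

\subsection{} Now let $\pi$ be an integrable system with section $z\colon B\to M$, and let $\Theta$ be any $\pi$-ample line bundle. We use the following facts from \cite[Cor.~2.7, Cor.~7.7, Prop.~8.7]{AF}; see also \cite[Sect.~1]{MSY}.
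\begin{itemize}
\item The group $J=\Pic^0(M/B)$ is smooth over $B$. In particular, $\Lie J=\rR^1\pi_*\cO_M$ is locally free.
\item The smooth locus $\Msm$ of $\pi$ is a commutative group scheme over $B$ with zero section $z$, and its action on itself extends to $M$.
\item The homomorphism $\kappa_\Theta\colon\Msm\to J$, $g\mapsto g^*\Theta\otimes\Theta^{-1}$, is \'etale.
\end{itemize}
The form $\sigma$ identifies $T^*B$ with $\Lie\Msm$. Composing with $d\kappa_\Theta$ and with the formal exponential map of $J$, one obtains a morphism
\[
i_\Theta\colon\hB\to J
\]
which identifies $\hB$ with the formal neighborhood of the zero section. This is the identification of \cite[Sect.~1]{MSY}, with respect to which (\ref{conj}) is stated. The Poincar\'e bundle $\cL$ is normalized by a trivialization along $z$.

\begin{proposition}\label{poinc}
There is a Lefschetz class $\eta$ such that the pullback of $\cL^\vee$ to $\hM$ under $i_\Theta$ is isomorphic to $\exp(\iota_v\eta)$.
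\end{proposition}

\noindent{\bf Proof.} Write $c_1(\Theta)$ for the class of the cocycle $d\log g_{VV'}$, where $g_{VV'}$ are transition functions of $\Theta$. The element of $\Lie\Msm$ corresponding to $dt_i$ acts on $M$ by $v_i$, up to a conventional sign which we absorb into $\eta$. Indeed, the two vertical vector fields agree along $z$, hence on the smooth fibers, hence everywhere. So $d\kappa_\Theta(dt_i)$ is the class of $v_i(g_{VV'})/g_{VV'}$. In other words, $d\kappa_\Theta$ is the image of $\iota_vc_1(\Theta)$ under
\begin{equation}\label{edge}
\rH^1(M,\pi^*T_B)\to\Gamma(B,\,\rR^1\pi_*\cO_M\otimes T_B).
\end{equation}

Exponentiation of cocycles defines a homomorphism from the formal completion of $\Lie J$ to that of $J$, with derivative the identity. In characteristic zero this property characterizes the exponential map. It follows that $\exp(\gamma)$ has classifying map $i_\Theta$ whenever (\ref{edge}) sends $\gamma$ to $d\kappa_\Theta$. If, in addition, $z^*\gamma=0$ in $\rH^1(B,T_B)$, then $\exp(\gamma)$ can be trivialized along $z$, and it is the pullback of $\cL$. (The isomorphisms on the $M_r$ are compatible, because a line bundle trivialized along $z$ has no non-trivial automorphisms.) It remains to find such a $\gamma$ which comes from a Lefschetz class. We do this by symmetrizing $\Theta$.

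The fibers of $\pi$ are reduced and the general one is smooth, so $M\setminus\Msm$ has codimension at least two. Hence $[-1]^*(\Theta|_{\Msm})$ extends uniquely to a line bundle $\Theta^-$ on $M$. The bundle $\Theta^-\otimes\Theta^{-1}$ is algebraically trivial on the smooth fibers, which are abelian varieties. For a flat projective morphism with integral geometric fibers, the subscheme of numerically trivial classes is closed in the relative Picard scheme \cite[Sect.~9.6]{Kl}. So $\Theta^-\otimes\Theta^{-1}$ is numerically trivial on all fibers, and $\Theta'=\Theta\otimes\Theta^-$ is $\pi$-ample. Put
\[
\gamma=\tfrac12\,\iota_vc_1(\Theta').
\]
The image of $\gamma$ under (\ref{edge}) agrees with $d\kappa_\Theta$ at the points with smooth fiber, hence everywhere, since $\rR^1\pi_*\cO_M$ is locally free.

Finally, $v$ is vertical, so $z^*\gamma$ is obtained by contraction from the image of $c_1(\Theta')$ in $\rH^1(B,z^*\Omega^1_{\Msm/B})$. The involution $[-1]$ fixes $z$, preserves the class of $\Theta'|_{\Msm}$, and acts by $-1$ on $z^*\Omega^1_{\Msm/B}$. That image is therefore zero, and $z^*\gamma=0$. We may take $\eta=-\frac12c_1(\Theta')$. \hfill$\blacksquare$

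\begin{theorem}\label{main}
Let $\pi\colon M\to B$ be an integrable system, $\Theta$ a $\pi$-ample line bundle, and $\cV$ a flat bundle on $M$ which becomes trivial on a finite \'etale cover. Then for $0\le k\le2n$
\[
i_\Theta^*\,\phi(\Omega^k_M\otimes\cV)\simeq\gr(P_k(\cV))|_{\hB}.
\]
In particular, the conjecture \textup{(\ref{conj})} of Maulik, Shen and Yin holds.
\end{theorem}

\noindent{\bf Proof.} Completion is exact on coherent sheaves and commutes with higher direct images under a proper morphism \cite[Sect.~4.1]{EGA}. By (\ref{fm}) and Proposition \ref{poinc}, the cohomology sheaf of the left-hand side in degree $q-n$ is thus
\[
\rR^q\hpi_*\bigl(\Omega^k_M\otimes\cV\otimes\exp(\iota_v\eta)\bigr)\otimes\omega_B^{-1}.
\]
Now apply Theorem \ref{lagr}. \hfill$\blacksquare$

\subsection{} The coefficients $\cV$ allow one to leave the zero section. Let $x\colon B\to J$ be a section with $\ell x=0$ for some $\ell\ge1$, and let $\cV_x$ be the restriction of $\cL^\vee$ to $M\times_Bx(B)=M$. The normalization of $\cL$ trivializes $\cV_x^{\otimes\ell}$, so $\cV_x$ carries a flat connection which becomes trivial on a cyclic \'etale cover. Every torsion point of a fiber of $J$ lies on such a section after an \'etale base change, because the $\ell$-torsion subgroup of $J$ is \'etale over $B$.

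\begin{corollary}\label{tors}
Identify the formal neighborhood of $x(B)\subset J$ with $\hB$ by means of $i_\Theta$ and translation by $x$. The restriction of $\phi(\Omega^k_M)$ to this neighborhood is isomorphic to $\gr(P_k(\cV_x))|_{\hB}$. In particular, $x(b)$ lies in the support of $\phi(\Omega^k_M)$ if and only if $b$ lies in the support of $P_k(\cV_x)$.
\end{corollary}

\noindent{\bf Proof.} Translation by $x$ pulls $\cL^\vee$ back to $\cL^\vee\otimes\cV_x$, and hence $\phi(\Omega^k_M)$ back to $\phi(\Omega^k_M\otimes\cV_x)$. The first claim follows from Theorem \ref{main}. For the second, the support of $\gr(P_k(\cV_x))$ is closed and conic, so it meets the zero section exactly in the support of $P_k(\cV_x)$. \hfill$\blacksquare$

\end{document}
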